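\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dimh}{\dim_H}
\newcommand{\dimb}{\dim_B}
\DeclareMathOperator{\supp}{supp}

\title{Random self-similar sets with arbitrary overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimension of random self-similar sets in $\bbR^d$ without any separation condition.
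If $s$ is the similarity dimension and $\tau$ is the $L^q$-spectrum of the deterministic mean
measure, then the Hausdorff and box dimensions almost surely equal $\min_{0\le q\le1}(qs-\tau(q))$
on non-extinction. For systems of homotheties, the formula holds simultaneously for all linear
images. This gives the dimension of every projection of fractal percolation with arbitrary
probabilities. We also show that if the law of the maps is not purely atomic, however singular it
may be, then the dimension is $\min\{d,s\}$, provided that the maps act irreducibly and have no
common fixed point. The proofs rest on a probabilistic pressure, a comparison with branching
processes in varying environments, and a discrete integration by parts.
\end{abstract}

\section{Introduction}

A \emph{random self-similar set} is obtained by replacing a ball with a random finite collection of
smaller copies, and repeating the procedure independently inside every copy. Examples include
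fractal percolation and the limit sets of branching random walks with geometrically decreasing steps
\cite{BGS09}. The dimension theory of these sets goes back to Falconer \cite{Fal86}, Graf
\cite{Gra87}, and Mauldin and Williams \cite{MW86}. They proved that if the copies do not overlap,
then the Hausdorff dimension is the solution $s$ of $\bbE\sum_i r_i^s=1$, where the $r_i$ are the
contraction ratios.

This leaves the problem of finding the dimension when the copies overlap. For deterministic systems
on the line, Hochman \cite{Hoc14} showed that the dimension does not drop under exponential
separation, and Rapaport \cite{Rap22} showed the same for algebraic ratios without exact overlaps.
Proofs of the full exact overlaps conjecture on the line have recently appeared in the preprints
\cite{OAI26,KK26}. The random problem has a further difficulty. Two pieces that coincide are not
redundant, since their futures are independent. The dimension therefore depends on how many pieces
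pile up at each place.

Liu and Wu \cite{LW02} showed that the Hausdorff and box dimensions agree without separation, but
did not identify their value. As far as we know, the value has been found only in special
situations, of three kinds. First, absolutely continuous randomness allows transversality arguments,
as in Jordan, Pollicott and Simon \cite{JPS07} and Koivusalo \cite{Koi14}. Second, the pieces may be
aligned with a grid. Dekking and Grimmett \cite{DG88} and Falconer \cite{Fal89} computed the
dimension of the projection of fractal percolation to a coordinate axis; see \cite{BF18} for
measures. More general lattice systems, governed by finitely many matrices, are studied by
Orgov\'anyi and Simon \cite{SO23,OS24}, mainly with regard to Lebesgue measure and interior. Third,
all projections are understood for percolation with equal probabilities, or under further conditions
on the probabilities \cite{RS14,RS15,SS18}, and for separated systems with dense rotations
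\cite{FJ14}.

Our starting point is an idea of B\'ar\'any, Koivusalo and Troscheit \cite{BKT25}, who study the
points approached infinitely often by a typical orbit in a self-similar set with the open set
condition. They weight each cylinder by the probability $1-(1-p)^m$ that at least one of $m$
independent trials visits it. The resulting \emph{probabilistic pressure} counts a heavily visited
cylinder only once, and they identify its root with a minimum of ordinary pressure roots over
$q\in[0,1]$.

We use this idea to solve the overlapping problem. For us the independent trials are the pieces of
the construction that land in the same dyadic cube. These pieces differ in position, size and
orientation, so there is no exact recursion. The key observation (Proposition~\ref{prop:compare}) is
that, up to a constant, the probabilistic pressure is smallest when they coincide. This reduces an
arbitrary system to a grid-aligned one.

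\subsection{Main results}

Let $B$ be the closed unit ball of $\bbR^d$, and write a similarity as $f(x)=r_fO_fx+t_f$ with $O_f$
orthogonal. Fix $0<a\le b<1$. A \emph{random IFS} is a random list $\Phi=(f_1,\dots,f_N)$ of
similarities such that
\[
  f_i(B)\subset B,\qquad a\le r_{f_i}\le b,\qquad 1<\bbE N<\infty .
\]
The list may be empty, it may contain repetitions, and its entries may depend on each other in any
way. Attach independent copies $\Phi^u=(f^u_1,\dots,f^u_{N^u})$ to the finite words $u$ over the
positive integers. Let $\cT$ be the Galton--Watson tree in which $u$ has children $u1,\dots,uN^u$.
Put $f_\emptyset=\mathrm{id}$, $f_{ui}=f_u\circ f^u_i$ and $r_u=r_{f_u}$. The random self-similar
set is
\[
  \Lambda=\bigcap_{n\ge0}\ \bigcup_{u\in\cT,\ |u|=n}f_u(B).
\]
It is non-empty exactly when $\cT$ is infinite, an event that we call \emph{survival}.

Define $s>0$, and a probability measure $\theta$ on similarities, by
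\[
  \bbE\sum_{i=1}^N r_{f_i}^s=1,\qquad \theta(E)=\bbE\sum_{i=1}^N r_{f_i}^s\one_E(f_i).
\]
The \emph{mean measure} $\mu$ is the law of $\lim_k G_1\circ\dots\circ G_k(0)$, where the $G_j$ are
independent with law $\theta$. If $\theta$ has finite support, then $\mu$ is an ordinary self-similar
measure. Let $\cD_n$ be the family of half-open dyadic cubes of side $2^{-n}$. With the convention
$0^0=0$, and with logarithms to base $2$, set
\[
  Z_n(q)=\sum_{Q\in\cD_n}\mu(Q)^q,\qquad
  \tau(q)=\tau_\mu(q)=-\lim_{n\to\infty}\tfrac1n\log Z_n(q),\qquad q\in[0,1].
\]
The limit exists and is continuous and concave in $q$, see Lemma~\ref{lem:tau}.

\begin{theorem}\label{thm:main}
For every random IFS, almost surely on survival,
\begin{equation}\label{eq:D}
  \dimh\Lambda=\dimb\Lambda=D:=\min_{q\in[0,1]}\bigl(qs-\tau(q)\bigr).
\end{equation}
\end{theorem}

In particular, the dimension depends only on the intensity $\bbE\sum_i\delta_{f_i}$, and not on the
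dependence between the maps. Our second result treats all linear images at once.

\begin{theorem}\label{thm:proj}
Suppose that $N$ is bounded and that all the maps are homotheties, that is, $O_f=I$. Then, almost
surely on survival, for every linear map $A\colon\bbR^d\to\bbR^{d'}$,
\[
  \dimh A\Lambda=\dimb A\Lambda=D(A):=\min_{q\in[0,1]}\bigl(qs-\tau_{A\mu}(q)\bigr).
\]
\end{theorem}

The third result shows that any diffuse randomness rules out a dimension drop. Call a family of
similarities \emph{irreducible} if its members have no common fixed point, and their orthogonal parts
have no common invariant subspace other than $\{0\}$ and $\bbR^d$. The second condition is automatic
when $d=1$.

\begin{theorem}\label{thm:diffuse}
Suppose that $\theta$ is not purely atomic and that $\supp\theta$ is irreducible. Then
$\tau(q)=d(q-1)$ on $[0,1]$ and, almost surely on survival, $\dimh\Lambda=\min\{d,s\}$.
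\end{theorem}

The non-atomic part of $\theta$ may have arbitrarily small mass and may live on a set of dimension
zero. Some irreducibility is needed, since otherwise $\Lambda$ could lie in a fixed hyperplane.

\subsection{Discussion for different values of \texorpdfstring{$s$}{s}}

Formula \eqref{eq:D} has three regimes, separated by $\alpha_0=\tau'(1-)$ and $\alpha_1=\tau'(0+)$.
If $s\le\alpha_0$, the minimum is attained at $q=1$ and $D=s$. Thus overlaps, even exact ones, cost
nothing when the construction is sparse enough. If $s\ge\alpha_1$, the minimum is attained at $q=0$
and $D=\dimb\supp\mu$. If $\alpha_0<s<\alpha_1$, then $D$ is the Legendre transform of $\tau$ at $s$,
and it is strictly smaller than both of these values.

For example, retain each of the maps $\lambda x\pm(1-\lambda)$ with probability $p>1/2$. Then $\mu$
is the Bernoulli convolution with parameter $\lambda$ for every $p$, and
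$s=\log(2p)/\log(1/\lambda)$. As $p$ varies, the dimension runs through these regimes. For the
reciprocal of the golden ratio, $\tau$ was computed by Lau and Ngai \cite{LN98}. At $p=1$ the set is
deterministic, so a closed formula for $\tau$ in general would include the deterministic dimension
problem. We do not give one. We do get closed formulas whenever the deterministic problem is
understood.

Following Barral and Feng \cite{BF21}, call a finite IFS $\{g_1,\dots,g_\ell\}$ with ratios
$\rho_i$ \emph{dimensional regular} if, for every positive probability vector $(p_i)$, its
self-similar measure has dimension $\min\{d,\sum p_i\log p_i/\sum p_i\log\rho_i\}$. On the line this
holds under exponential separation \cite{Hoc14}, and for algebraic ratios without exact overlaps
\cite{Rap22}. By the preprints \cite{OAI26,KK26} it holds whenever there are no exact overlaps; none
of our proofs uses this.

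\begin{corollary}\label{cor:finite}
Suppose that the maps of $\Phi$ belong to a dimensional regular IFS $\{g_1,\dots,g_\ell\}$, and let
$m_i>0$ be the expected number of copies of $g_i$ in $\Phi$. Then, almost surely on survival,
\[
  \dimh\Lambda=\min\Bigl\{d,\min_{q\in[0,1]}P(q)\Bigr\},\qquad\text{where}\quad
  \sum_{i=1}^\ell m_i^q\rho_i^{P(q)}=1 .
\]
If $m_i\le1$ for all $i$, this equals $\min\{d,s\}$.
\end{corollary}

With $m_i=p_ie^\alpha$, the inner minimum is the dimension formula of \cite{BKT25}.

Next consider fractal percolation in the unit square. Each square is divided into $K^2$ equal
subsquares, and the one in position $(i,j)\in\{0,\dots,K-1\}^2$ is kept with probability
$p_{ij}\in[0,1]$, where $\sum p_{ij}>1$. Here $s=\log\sum p_{ij}/\log K$.

\begin{corollary}\label{cor:perc}
Almost surely on survival, the following hold for all $A(x,y)=\beta x+\gamma y$.
\begin{enumerate}[(i)]
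\item If $\beta,\gamma$ are linearly independent over $\mathbb Q$, then $\dimh A\Lambda=\min\{1,s\}$.
\item If $\beta,\gamma\in\bbZ$, put $F(X)=\sum p_{ij}X^{\beta i+\gamma j}$, and let $c_n(z)$ be the
coefficient of $X^z$ in $\prod_{k=0}^{n-1}F(X^{K^k})$. Then
\[
  \dimh A\Lambda=\min_{q\in[0,1]}\ \lim_{n\to\infty}\frac{\log\sum_{z\in\bbZ}c_n(z)^q}{n\log K}.
\]
\end{enumerate}
\end{corollary}

Up to scaling, these cases cover every direction. For $A(x,y)=x$ we recover the formula
$\min_q\log\sum_i(\sum_jp_{ij})^q/\log K$ of \cite{DG88,Fal89}.

Finally, Theorem~\ref{thm:diffuse} has a deterministic consequence.

\begin{corollary}\label{cor:hochman}
The attractor of an uncountable, compact, irreducible family of contracting similarities of $\bbR^d$
has Hausdorff dimension $d$.
\end{corollary}

For $d=1$ this was conjectured by Hochman \cite{Hoc17}. He proved it for families of positive
dimension and showed that it follows from the exact overlaps conjecture, so that case is now also a
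consequence of \cite{OAI26,KK26}. Our proof is direct and works in every dimension.

\subsection{Structure of the paper}

Section~\ref{sec:pressure} proves the comparison inequality and identifies the probabilistic pressure
with $D$. The upper bounds are in Section~\ref{sec:upper}. The lower bounds, obtained from separated
Cantor subsets, are in Section~\ref{sec:lower}. Section~\ref{sec:diffuse} computes $\tau$ for diffuse
systems and is independent of Sections~\ref{sec:upper} and~\ref{sec:lower}. We assemble the results in
Section~\ref{sec:complete}.

\section{Preliminaries and the probabilistic pressure}\label{sec:pressure}

In this section $c$ and $C$ are positive constants that depend only on $d$, $a$ and $s$, and may
change from line to line. Let $\cN_n(E)$ be the number of cubes of $\cD_n$ that meet $E$. Two cubes of
$\cD_n$ are \emph{neighbours} if their distance is at most $2^{-n}$. Every cube has $5^d$ neighbours,
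itself included.

For $n\ge1$ let $\Gamma_n$ be the set of $u\in\cT$ with $r_u\le2^{-n}<r_{u^-}$, where $u^-$ is the
parent of $u$. This set is finite, and $r_u>a2^{-n}$ on it. We have
\begin{equation}\label{eq:decomp}
  \Lambda=\bigcup_{u\in\Gamma_n}f_u(\Lambda_u),
\end{equation}
where $\Lambda_u$ is the set generated by the subtree at $u$. Given the construction down to
$\Gamma_n$, the sets $\Lambda_u$ are independent copies of $\Lambda$. For $R\in\cD_n$ put
\[
  Y_n(R)=\#\{u\in\Gamma_n: f_u(0)\in R\},\qquad M_n(R)=\bbE Y_n(R).
\]
If $u\in\Gamma_n$ and $f_u(0)\in R$, then $f_u(B)$ is contained in the union of the neighbours of $R$.

\subsection{The mean measure}

We begin with a lemma on changing the grid.

\begin{lemma}\label{lem:grid}
Let $\Psi\ge0$ be a monotone, finitely subadditive function on the $\sigma$-compact subsets of
$\bbR^d$, and let $g$ be a similarity with $r_g\ge a2^{-n}$. Then for all $k\ge0$,
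\[
  \sum_{Q\in\cD_{n+k}}\Psi(g^{-1}Q)\ge c\sum_{Q'\in\cD_k}\Psi(Q').
\]
\end{lemma}

\begin{proof}
Bound $\Psi(Q')$ by the sum of $\Psi(g^{-1}Q)$ over those $Q$ for which $g^{-1}Q$ meets $Q'$. Each
$g^{-1}Q$ has diameter at most $\sqrt d\,2^{-k}/a$, so it meets at most $C$ cubes $Q'$.
\end{proof}

For finitely supported $\theta$, the existence of $\tau$ is due to Peres and Solomyak \cite{PS00}. We
include a proof in our setting, since we need uniform constants.

\begin{lemma}\label{lem:tau}
The limit $\tau$ exists and is continuous and concave on $[0,1]$. For all $n\ge1$ and $q\in[0,1]$,
\begin{equation}\label{eq:MZ}
  c\,2^{nqs}Z_n(q)\le\sum_{R\in\cD_n}M_n(R)^q\le C\,2^{nqs}Z_n(q),\qquad Z_n(q)\le C\,2^{-n\tau(q)}.
\end{equation}
Moreover, along $n=2^j$,
\begin{equation}\label{eq:minlim}
  \min_{q\in[0,1]}\frac1n\log\sum_{R\in\cD_n}M_n(R)^q\longrightarrow D .
\end{equation}
\end{lemma}

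\begin{proof}
Let $\theta_n$ be the law of $G_1\circ\dots\circ G_k$, stopped at the first $k$ for which its ratio is
at most $2^{-n}$. Then $\mu=\int g\mu\,d\theta_n(g)$. Summing over generations in the definition of
$\theta$ gives $\theta_n(E)=\bbE\sum_{u\in\Gamma_n}r_u^s\one_E(f_u)$. For $R\in\cD_n$ let
\[
  \mu_R=\int_{\{g(0)\in R\}}g\mu\,d\theta_n(g),
\]
and let $w_R$ be its total mass. Then $a^s2^{-ns}M_n(R)\le w_R\le2^{-ns}M_n(R)$. Since
$\mu=\sum_R\mu_R$ and $\mu_R$ is carried by the neighbours of $R$, each of $w_R$ and $\mu(R)$ is at
most the sum of the other over the neighbours of $R$. As $t\mapsto t^q$ is subadditive,
$\sum_Rw_R^q$ and $Z_n(q)$ agree up to a factor $5^d$. This proves the first part of \eqref{eq:MZ}.

A cube $Q\in\cD_{n+k}$ is charged by at most $5^d$ of the measures $\mu_R$, so
$\mu(Q)^q\ge5^{-d}\sum_R\mu_R(Q)^q$. If $w_R>0$, then Jensen's inequality and Lemma~\ref{lem:grid},
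applied to $\Psi=\mu(\cdot)^q$, give
\[
  \sum_{Q\in\cD_{n+k}}\mu_R(Q)^q\ge
  w_R^{q-1}\int_{\{g(0)\in R\}}\sum_{Q\in\cD_{n+k}}\mu(g^{-1}Q)^q\,d\theta_n(g)\ge c\,w_R^qZ_k(q).
\]
Hence $Z_{n+k}(q)\ge c_0Z_n(q)Z_k(q)$ for a constant $c_0>0$. By Fekete's lemma, the functions
$\varphi_n(q)=\frac1n\log(c_0Z_n(q))$ converge to their supremum $-\tau(q)$, which is finite because
$Z_n(q)\le C2^{nd}$. This gives the last bound in \eqref{eq:MZ}.

Each $\varphi_n$ is convex and continuous on $[0,1]$. So $-\tau$ is convex and lower semicontinuous,
and therefore continuous. Along $n=2^j$ the sequence $\varphi_n$ is non-decreasing, so it converges
uniformly by Dini's theorem. Now \eqref{eq:minlim} follows from \eqref{eq:MZ}.
\end{proof}

\subsection{Branching processes in varying environments}

Let $\cR$ be a non-empty finite set, and let $Y(R)$, $R\in\cR$, be non-negative integer-valued random
variables with means $M(R)\in(0,\infty)$. For $\mathbf R=(R_1,\dots,R_k)\in\cR^k$, consider the
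branching process that starts from $m$ individuals and uses the law of $Y(R_j)$ to produce generation
$j$. Let $\pi_m(\mathbf R)$ be the probability that generation $k$ is non-empty.

The next lemma is essentially due to Dekking \cite{Dek87}, see also \cite{DG88}. We give a short proof,
which combines Agresti's second moment bound \cite{Agr75} with the identification of the two pressures
in \cite{BKT25}.

\begin{lemma}\label{lem:bp}
We have
\[
  \liminf_{k\to\infty}\frac1k\log\sum_{\mathbf R\in\cR^k}\pi_1(\mathbf R)\ge
  \min_{q\in[0,1]}\varphi(q),\qquad\text{where}\quad\varphi(q)=\log\sum_{R\in\cR}M(R)^q .
\]
\end{lemma}

\begin{proof}
Truncating the $Y(R)$ at a high level decreases the left side and changes the right side arbitrarily
little. So we may assume that they are bounded. Put $V=\max_R\operatorname{Var}Y(R)/M(R)^2$ and
$\Pi_j=M(R_1)\cdots M(R_j)$, with $\Pi_0=1$. The size $\xi_k$ of generation $k$ has mean $\Pi_k$, and
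\[
  \frac{\operatorname{Var}\xi_k}{\Pi_k^2}=\sum_{j=1}^k\frac{\operatorname{Var}Y(R_j)}{M(R_j)^2\,\Pi_{j-1}}.
\]
By the Cauchy--Schwarz inequality, $\pi_1(\mathbf R)\ge(1+Vk)^{-1}\min_{0\le j\le k}\Pi_j$.

Shift $\mathbf R$ cyclically so that it starts just after an index at which $\Pi_j$ is minimal. All
partial products of the shifted word are at least $\min\{1,\Pi_k\}$. Every word arises in this way from
at most $k$ words, so
\[
  \sum_{\mathbf R}\pi_1(\mathbf R)\ge\frac1{k(1+Vk)}\sum_{\mathbf R}\min\{1,\Pi_k\}.
\]
Let $q$ minimise $\varphi$ on $[0,1]$. Choose $R_1,R_2,\dots$ independently with probabilities
$M(R)^q2^{-\varphi(q)}$. Then $X_k=\frac1k\log\Pi_k$ is bounded and converges almost surely to
$\gamma=\varphi'(q)$. By minimality, $\gamma\ge0$ if $q=0$, $\gamma=0$ if $0<q<1$, and $\gamma\le0$ if
$q=1$. In each case $\min\{0,\gamma\}=q\gamma$. Jensen's inequality now gives
\begin{align*}
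  \frac1k\log\sum_{\mathbf R}\min\{1,\Pi_k\}
  &=\varphi(q)+\frac1k\log\bbE\bigl(\min\{1,\Pi_k\}\Pi_k^{-q}\bigr)\\
  &\ge\varphi(q)+\bbE\bigl(\min\{0,X_k\}-qX_k\bigr)\longrightarrow\varphi(q).\qedhere
\end{align*}
\end{proof}

\subsection{The comparison inequality}

Write $h(E)=\bbP(\Lambda\cap E\ne\emptyset)$. For integers $m\ge1$ define
\[
  \Psi_m(E)=1-(1-h(E))^m,\qquad S_n(m)=\sum_{Q\in\cD_n}\Psi_m(Q),
\]
and put $S_n(0)=0$. The number $\Psi_m(E)$ is the probability that the union of $m$ independent copies
of $\Lambda$ meets $E$. In particular, $\Psi_m$ is monotone and subadditive, and $S_n(m)$ is the
expected number of cubes of $\cD_n$ that this union meets. The \emph{probabilistic pressure} is the
exponential growth rate of $S_n(1)=\bbE\cN_n(\Lambda)$.

\begin{proposition}\label{prop:compare}
Let $Y_n^1(R),Y_n^2(R),\dots$ be independent copies of $Y_n(R)$. For all $n,m\ge1$ and $k\ge0$,
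\[
  S_{n+k}(m)\ge c\sum_{R\in\cD_n}\bbE\,S_k\bigl(Y_n^1(R)+\dots+Y_n^m(R)\bigr).
\]
\end{proposition}

\begin{proof}
Run $m$ independent constructions and decompose each by \eqref{eq:decomp}. For $R\in\cD_n$, let $E_R$
be the union of the pieces $f_u(\Lambda_u)$, from all $m$ constructions, for which $f_u(0)\in R$. A
cube of $\cD_{n+k}$ meets at most $5^d$ of the sets $E_R$. Hence
\[
  S_{n+k}(m)\ge5^{-d}\sum_{R\in\cD_n}\bbE\cN_{n+k}(E_R).
\]
Condition on all $m$ constructions down to $\Gamma_n$. Suppose that $E_R$ consists of $y\ge1$ pieces,
with maps $g_1,\dots,g_y$. The inequality of arithmetic and geometric means says that
$\prod_{j=1}^yx_j\le\frac1y\sum_{j=1}^yx_j^y$ for $x_j\ge0$. Since the pieces are conditionally
independent, the conditional expectation of $\cN_{n+k}(E_R)$ is
\[
  \sum_{Q\in\cD_{n+k}}\Bigl(1-\prod_{j=1}^y\bigl(1-h(g_j^{-1}Q)\bigr)\Bigr)
  \ge\frac1y\sum_{j=1}^y\ \sum_{Q\in\cD_{n+k}}\Psi_y(g_j^{-1}Q)\ge c\,S_k(y),
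\]
where the last step is Lemma~\ref{lem:grid}. Finally, $y$ has the law of $Y_n^1(R)+\dots+Y_n^m(R)$.
\end{proof}

The constant in Proposition~\ref{prop:compare} depends neither on $n$ nor on $m$. This allows us to
iterate.

\begin{proposition}\label{prop:pressure}
We have $S_n(1)\le C2^{nD}$ for all $n\ge1$, and $\limsup_{n\to\infty}\frac1n\log S_n(1)=D$.
\end{proposition}

\begin{proof}
By \eqref{eq:decomp},
\begin{equation}\label{eq:occupied}
  \cN_n(\Lambda)\le5^d\,\#\{R\in\cD_n:Y_n(R)>0\}.
\end{equation}
For every $q\in[0,1]$ we have $\bbP(Y_n(R)>0)\le\min\{1,M_n(R)\}\le M_n(R)^q$. So \eqref{eq:MZ} gives
$S_n(1)\le C2^{n(qs-\tau(q))}$. Minimising over $q$ proves the first claim.

For the lower bound, fix $n$. Apply the notation of Lemma~\ref{lem:bp} to
$\cR=\{R\in\cD_n:M_n(R)>0\}$ and $Y=Y_n$. We claim that for all $k\ge0$ and $m\ge0$,
\[
  S_{kn}(m)\ge\bbP(\Lambda\ne\emptyset)\,c^k\sum_{\mathbf R\in\cR^k}\pi_m(\mathbf R),
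\]
where $c$ is the constant of Proposition~\ref{prop:compare}. For $k=0$ this says that
$S_0(m)\ge\bbP(\Lambda\ne\emptyset)$ when $m\ge1$, which is clear. The induction step follows from
Proposition~\ref{prop:compare} and the identity
\[
  \pi_m(R_1,\dots,R_k)=\bbE\,\pi_{Y_n^1(R_1)+\dots+Y_n^m(R_1)}(R_2,\dots,R_k).
\]
Since $\bbP(\Lambda\neq\emptyset)>0$, Lemma~\ref{lem:bp} yields
\[
  \liminf_{k\to\infty}\frac1{kn}\log S_{kn}(1)\ge\frac{\log c}n+
  \min_{q\in[0,1]}\frac1n\log\sum_{R\in\cD_n}M_n(R)^q .
\]
By \eqref{eq:minlim}, the right side tends to $D$ along $n=2^j$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

\subsection{Upper bound for the random set}

\begin{proposition}\label{prop:upper}
Almost surely, $\overline{\dim}_B\Lambda\le D$.
\end{proposition}

\begin{proof}
Let $\epsilon>0$. Proposition~\ref{prop:pressure} and Markov's inequality give
$\bbP(\cN_n(\Lambda)>2^{n(D+\epsilon)})\le C2^{-n\epsilon}$. Apply the Borel--Cantelli lemma.
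\end{proof}

\subsection{Upper bound for all linear images}

Assume the hypotheses of Theorem~\ref{thm:proj}. By scaling, it is enough to consider linear maps with
$\|A\|\le1$. For such $A$, the set $A\Lambda$ is generated by the random IFS
$(y\mapsto r_{f_i}y+At_{f_i})_{i\le N}$. These maps send the unit ball of $\bbR^{d'}$ into itself. The
system has the same $a$ and $s$ as $\Phi$, and its mean measure is $A\mu$. Hence
Section~\ref{sec:pressure} applies to it with constants that do not depend on $A$.

\begin{proposition}\label{prop:upperproj}
Almost surely, $\overline{\dim}_BA\Lambda\le D(A)$ for all $A$.
\end{proposition}

\begin{proof}
Since $N$ is bounded, there is $\beta>0$ with $\#\Gamma_L\le2^{\beta L}$ for all $L\ge1$. Fix
$\epsilon>0$, and then $p\geq2$ with $\epsilon p>\max\{2\beta,dd'\}$. Let $x_n$ be the $L^p$ norm of
$\cN_n(A\Lambda)$. By \eqref{eq:decomp},
\[
  \cN_{n+L}(A\Lambda)\le3^{d'}\sum_{u\in\Gamma_L}\cN_n(A\Lambda_u).
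\]
Rosenthal's inequality \cite{Ros70} states that independent non-negative random variables satisfy
$\|\sum X_j\|_p\le C_p\bigl(\sum\bbE X_j+(\sum\bbE X_j^p)^{1/p}\bigr)$. We apply it conditionally on
the construction down to $\Gamma_L$. Together with Proposition~\ref{prop:pressure}, it gives
\[
  x_{n+L}\le3^{d'}C_p\bigl(C2^{\beta L}2^{nD(A)}+2^{\beta L/p}x_n\bigr).
\]
Fix $L$ so large that $3^{d'}C_p\le2^{\epsilon L/2}$. Then
$x_{n+L}\le C'2^{nD(A)}+2^{\epsilon L}x_n$. As $D(A)\ge0$, induction gives
$x_n\le C''2^{n(D(A)+2\epsilon)}$, with $C''$ independent of $n$ and $A$. Therefore
\begin{equation}\label{eq:tail}
  \bbP\bigl(\cN_n(A\Lambda)>2^{n(D(A)+3\epsilon)}\bigr)\le(C'')^p\,2^{-n\epsilon p}.
\end{equation}

For each $n$, partition $\{\|A\|\le1\}$ into $O(2^{ndd'})$ cells of diameter at most $2^{-n}$. In each
cell choose a map $A'$ for which $D(A')$ is within $\epsilon$ of the infimum of $D$ over the cell.
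Since $\epsilon p>dd'$, \eqref{eq:tail} and the Borel--Cantelli lemma show that almost surely, for all
large $n$, every chosen map satisfies $\cN_n(A'\Lambda)\le2^{n(D(A')+3\epsilon)}$. For any $A$ in the
same cell,
\[
  \cN_n(A\Lambda)\le5^{d'}\cN_n(A'\Lambda)\le5^{d'}2^{n(D(A)+4\epsilon)}.
\]
Let $\epsilon\to0$ along a sequence.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We use the separated case in the following form.

\begin{theorem}[\cite{Fal86,Gra87,MW86}]\label{thm:separated}
If $N$ is bounded and the balls $f_1(B),\dots,f_N(B)$ are almost surely pairwise disjoint, then
$\dimh\Lambda=s$ almost surely on survival.
\end{theorem}

\subsection{A separated Cantor subset}

Passing from box counts to a separated subsystem is a familiar step, compare \cite{LW02}.

\begin{lemma}\label{lem:select}
Let $0<t<D$. There are $n\ge1$ and a subset $\Gamma'\subset\Gamma_n$, determined by the construction
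down to $\Gamma_n$, such that $\#\Gamma'$ is bounded, $\bbE\sum_{u\in\Gamma'}r_u^t>1$, and
\[
  |f_u(0)-f_v(0)|\ge3\cdot2^{-n}\quad\text{for distinct }u,v\in\Gamma'.
\]
\end{lemma}

\begin{proof}
Split $\cD_n$ into $4^d$ classes according to the coordinates of the cubes modulo $4$. Distinct cubes
in one class are at distance at least $3\cdot2^{-n}$. By \eqref{eq:occupied}, in one of the classes the
expected number of cubes with $Y_n(R)>0$ is at least $20^{-d}S_n(1)$. For each such cube, put into
$\Gamma'$ the lexicographically first $u\in\Gamma_n$ with $f_u(0)\in R$. Then
\[
  \bbE\sum_{u\in\Gamma'}r_u^t\ge20^{-d}a^t2^{-nt}S_n(1).
\]
By Proposition~\ref{prop:pressure}, this exceeds $1$ for a suitable $n$.
\end{proof}

\begin{proposition}\label{prop:lower}
Almost surely on survival, $\dimh\Lambda\ge D$.
\end{proposition}

\begin{proof}
We may assume that $D>0$. Let $0<t<D$ and take $\Gamma'$ from Lemma~\ref{lem:select}. Apply the same
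selection rule to the subtree at each selected vertex, and continue in this way. We obtain a set
$\Lambda'\subset\Lambda$ generated by the random IFS $(f_u)_{u\in\Gamma'}$. The balls $f_u(B)$,
$u\in\Gamma'$, are disjoint, and this system has similarity dimension greater than $t$. By
Theorem~\ref{thm:separated}, $\dimh\Lambda'>t$ with positive probability.

For $v\in\cT$, let $\Lambda'_v$ be the corresponding set built from the subtree at $v$. The sets
belonging to the vertices of one generation are conditionally independent copies of $\Lambda'$. On
survival, the generation sizes almost surely tend to infinity. Hence, almost surely on survival,
$\dimh\Lambda'_v>t$ for some $v\in\cT$. Since $f_v(\Lambda'_v)\subset\Lambda$, the claim follows on
letting $t\uparrow D$.
\end{proof}

\subsection{Lower bound for all linear images}

The subsystem above remains separated when the linear map is perturbed. This is the mechanism behind the
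semicontinuity results of Hochman and Shmerkin \cite{HS12}.

\begin{proposition}\label{prop:lowerproj}
Under the hypotheses of Theorem~\ref{thm:proj}, almost surely on survival, $\dimh A\Lambda\ge D(A)$ for
all $A$.
\end{proposition}

\begin{proof}
Fix a rational $t>0$, and a map $A_0$ with $\|A_0\|\le1$ and $D(A_0)>t$. Apply Lemma~\ref{lem:select}
to the system that generates $A_0\Lambda$. For distinct $u,v\in\Gamma'$, and for $x\in f_u(B)$ and
$y\in f_v(B)$, we have $|A_0(x-y)|\ge2^{-n}$. In particular, the balls $f_u(B)$, $u\in\Gamma'$, are
disjoint in $\bbR^d$. Define $\Lambda'_v\subset\bbR^d$ as in the previous proof. Almost surely on
survival, some $v\in\cT$ satisfies $\dimh\Lambda'_v>t$.

Suppose that $\|A-A_0\|<2^{-n-2}$. For $x,y$ as above, $|x-y|\le2$, and so
\[
  |A(x-y)|\ge2^{-n-1}\ge2^{-n-2}|x-y|.
\]
Any two distinct points of $f_v(\Lambda'_v)$ are the images of such a pair under a homothety, so they
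satisfy $|A(x-y)|\ge2^{-n-2}|x-y|$ as well. Thus $A$ is bi-Lipschitz on $f_v(\Lambda'_v)$. Almost surely
on survival, we conclude that $\dimh A\Lambda>t$ for all $A$ in a deterministic neighbourhood of $A_0$.

Countably many of these neighbourhoods cover $\{A:\|A\|\le1,\ D(A)>t\}$. Intersecting the corresponding
events, and then intersecting over rational $t$, completes the proof.
\end{proof}

\section{The mean measure of a diffuse system}\label{sec:diffuse}

Throughout this section we assume the hypotheses of Theorem~\ref{thm:diffuse}. We show that $\mu$ is
almost translation invariant at all small scales. A non-atomic law can be perturbed by arbitrarily small
amounts, so many different factors of $G_1\circ G_2\circ\cdots$ can each move the limit point by about
the same distance. The principle that such perturbations accumulate comes from Hochman's work
\cite{Hoc14} and from the variance summation method of Kittle and Kogler \cite{KK24}. We implement it
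with exchangeable pairs, in the manner of Stein \cite{Ste86}.

Write $\theta^{*l}$ for the law of $G_1\circ\dots\circ G_l$, and $|\lambda|$ for the total mass of a
measure $\lambda$. For an affine map $g$, put $\|g\|=\sup_B|g|$. The Lipschitz constant of $g$ is at most
$\|g\|$. Matrices carry the Hilbert--Schmidt norm.

\subsection{Construction of exchangeable pairs}

\begin{lemma}\label{lem:pairs}
Let $0<\eta<1$. There are $L\ge1$, $c_\eta>0$, and a measurable family of measures $\lambda_t$, $t>0$, on
triples $(F,F',\Delta)$ consisting of two similarities and a vector, with the following properties.
\begin{enumerate}[(P1)]
\item $\lambda_t$ is invariant under $(F,F',\Delta)\mapsto(F',F,-\Delta)$, and its first marginal is at
most $\theta^{*L}$.
\item $\lambda_t$-almost everywhere, $c_\eta t\le|\Delta|\le t$ and
$|F(y)-F'(y)-\Delta|\le\eta|\Delta|$ for all $y\in B$.
\item If $\lambda_t\ne0$, the mean of $\Delta\Delta^T/|\Delta|^2$ under $\lambda_t/|\lambda_t|$ is within
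$\eta$ of $I/d$.
\item $\lambda_t=0$ for $t\ge a^{-L}$. Moreover, there is a function $W$, with $W(t)\to\infty$ as
$t\to0$, such that $\sum_j|\lambda_{t_j}|\ge W(t_0)$ whenever $t_j\uparrow\infty$ and
$a^Lt_{j+1}\le t_j$ for all $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first draw two consequences from irreducibility. The affine hull of $\supp\mu$ is mapped into itself
by every $f\in\supp\theta$, so it is all of $\bbR^d$. Choose affinely independent points
$y_0,\dots,y_d\in\supp\mu$. There is $c_1>0$ such that $\max_i|g(y_i)|\ge c_1\|g\|$ for every affine map
$g$. Since $\mu=\int g\mu\,d\theta^{*l}(g)$ for all $l$, we can choose $L_2$ so large that the sets
\[
  \mathcal G_i=\{g: g(B)\subset B(y_i,c_1\eta)\},\qquad 0\le i\le d,
\]
all have positive $\theta^{*L_2}$-measure. Let $c_2$ be the least of these measures.

Next, $S\mapsto\int O_fSO_f^T\,d\theta(f)$ is a linear contraction on the space of symmetric matrices. By
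strict convexity of the norm, a fixed point commutes with $O_f$ for every $f\in\supp\theta$. Its
eigenspaces are then invariant, so it is a multiple of $I$. By the mean ergodic theorem, there is $L_1$
such that for every unit vector $e$,
\begin{equation}\label{eq:cesaro}
  \Bigl\|\frac1{L_1}\sum_{l=0}^{L_1-1}\int O_gee^TO_g^T\,d\theta^{*l}(g)-\frac Id\Bigr\|\le\eta .
\end{equation}
Put $L=L_1+L_2$.

Now let $\theta_c\ne0$ be the non-atomic part of $\theta$. Given $\delta>0$, partition $\supp\theta$ into
finitely many Borel sets $E$ of diameter at most $\delta$. Consider
\[
  \sum_{E:\ \theta_c(E)>0}\frac{\theta_c|_E\otimes\theta_c|_E}{\theta_c(E)} .
\]
This measure is symmetric, has marginals $\theta_c$, and gives no mass to the diagonal. So its
restriction to $\{\|f-f'\|\ge\delta'\}$ keeps at least half of the mass if $\delta'$ is small. By
induction we obtain symmetric measures $\kappa_1,\kappa_2,\dots$ with marginals at most $\theta$ and with
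$|\kappa_j|\ge|\theta_c|/2$, such that $\kappa_j$ is carried by
\[
  \{\delta_j'\le\|f-f'\|\le\delta_j\},\qquad\text{where }\delta_1=1\text{ and }\delta_{j+1}=a^L\delta_j'>0 .
\]
Let $\kappa^t$ be the restriction of $\sum_j\kappa_j$ to $\{a^Lt<\|f-f'\|\le t\}$. At most one $\kappa_j$
contributes to $\kappa^t$, so the marginals of $\kappa^t$ are at most $\theta$.

To define $\lambda_t$, integrate over the following data:
\begin{itemize}
\item a uniform $l\in\{0,\dots,L_1-1\}$, and maps $g_0$, $g_1$ with laws $\theta^{*l}$,
$\theta^{*(L_1-1-l)}$;
\item independently, a pair $(f,f')$ distributed according to $\kappa^t$, together with the least index
$i$ that maximises $|f(y_i)-f'(y_i)|$;
\item a map $g$ distributed according to $c_2\,\theta^{*L_2}(\,\cdot\mid\mathcal G_i)$, a measure of mass
$c_2$ that is at most $\theta^{*L_2}$.
\end{itemize}
Let $\lambda_t$ be the resulting distribution of
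\[
  F=g_0\circ f\circ g\circ g_1,\qquad F'=g_0\circ f'\circ g\circ g_1,\qquad
  \Delta=r_{g_0}O_{g_0}\bigl(f(y_i)-f'(y_i)\bigr).
\]
Then $|\lambda_t|=c_2|\kappa^t|$, and (P1) holds by construction.

For $y\in B$, the point $z=g(g_1(y))$ is within $c_1\eta$ of $y_i$. Hence
\[
  |(f-f')(z)-(f-f')(y_i)|\le c_1\eta\|f-f'\|\le\eta\,|(f-f')(y_i)|.
\]
This proves (P2), with $c_\eta=c_1a^{L_1+L}$. Property (P3) follows from \eqref{eq:cesaro}, because
$(l,g_0)$ is independent of $(f,f')$.

The first part of (P4) holds because $\delta_1=1$. For the second, the intervals $(a^Lt_j,t_j]$ cover
$(t_0,\infty)$. So we can take $W(t)=c_2\sum_j\kappa_j\{\|f-f'\|>t\}$, which tends to infinity as
$t\to0$.
\end{proof}

\subsection{Integration by parts}

Let $\mathcal C$ be the set of $C^2$ functions $\psi\colon\bbR^d\to\bbR$ such that $\psi$, its gradient and
its Hessian are all bounded by $1$ in norm.

\begin{proposition}\label{prop:ibp}
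If $X$ has law $\mu$, then $\sup_{\psi\in\mathcal C}|\bbE\nabla\psi(X/\rho)|\to0$ as $\rho\to0$.
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1)$, an integer $M\ge1$, and $\rho>0$. We generate maps $F_1,F_2,\dots$ one at a time, and
declare some of the steps \emph{active}. Let $\mathcal H_j$ be the $\sigma$-algebra of all choices made in
the first $j$ steps. Put $P_j=F_1\circ\dots\circ F_j$, with $P_0=\mathrm{id}$, and $t_j=\eta\rho/r_{P_j}$.

Given $\mathcal H_{j-1}$, step $j$ is as follows. If $M$ steps have already been active, it is inactive and
$F_j$ has law $\theta^{*L}$. Otherwise, put $\lambda=\lambda_{t_{j-1}}$. With probability $|\lambda|$ the
step is active, and $(F_j,F'_j,\Delta_j)$ has law $\lambda/|\lambda|$. With the remaining probability it is
inactive, and $F_j$ is drawn from the normalised difference of $\theta^{*L}$ and the first marginal of
$\lambda$. This is possible by (P1).

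In all cases, the conditional law of $F_j$ given $\mathcal H_{j-1}$ is $\theta^{*L}$. Hence
$X=\lim_jP_j(0)$ has law $\mu$. Moreover, $X=P_{j-1}(F_j(U_j))$, where
$U_j=\lim_kF_{j+1}\circ\dots\circ F_k(0)$ is independent of $\mathcal H_j$.

Let $J\le M$ be the number of active steps. By (P4), no step beyond some deterministic index is active. The
sum over $j$ of the conditional probabilities that step $j$ is active has expectation $\bbE J\le M$. On
$\{J<M\}$ this sum is at least $W(\eta\rho)$, again by (P4). Therefore
\begin{equation}\label{eq:J}
  \bbP(J<M)\le M/W(\eta\rho).
\end{equation}

On an active step define
\[
  v_j=\rho^{-1}r_{P_{j-1}}O_{P_{j-1}}\Delta_j,\qquad e_j=\frac{v_j}{|v_j|},\qquad
  w_j=\frac{v_j}{|v_j|^2},\qquad X_j'=P_{j-1}(F_j'(U_j)).
\]
On an inactive step put $v_j=e_j=w_j=0$ and $X_j'=X$. By (P2), on an active step,
\[
  c_\eta\eta\le|v_j|\le\eta,\qquad \bigl|(X-X'_j)/\rho-v_j\bigr|\le\eta|v_j|.
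\]
For $\psi\in\mathcal C$, Taylor's formula then gives
\[
  \bigl|\psi(X/\rho)-\psi(X_j'/\rho)-v_j\cdot\nabla\psi(X/\rho)\bigr|\le\eta|v_j|+2|v_j|^2\le3\eta|v_j|.
\]
The symmetry in (P1) exchanges $X$ with $X'_j$ and changes the sign of $w_j$. Since $U_j$ is independent of
$\mathcal H_j$, it follows that
\[
  2\,\bbE\bigl(w_j\psi(X/\rho)\bigr)=\bbE\bigl(w_j(\psi(X/\rho)-\psi(X'_j/\rho))\bigr).
\]
Combining the last two displays and summing over $j$, we obtain
\begin{equation}\label{eq:stein}
  \Bigl|\bbE\Bigl(\sum_je_je_j^T\,\nabla\psi(X/\rho)\Bigr)\Bigr|\le2\,\bbE\Bigl|\sum_jw_j\Bigr|+3\eta M .
\end{equation}

By (P1), the $w_j$ are martingale differences. Hence
$\bbE|\sum_jw_j|^2=\sum_j\bbE|w_j|^2\le M(c_\eta\eta)^{-2}$. Let $\Sigma_j$ be the conditional mean of
$e_je_j^T$, given $\mathcal H_{j-1}$ and whether step $j$ is active. By (P3), $\Sigma_j$ is within $\eta$ of
$I/d$ on active steps, and it vanishes on inactive ones. The matrices $e_je_j^T-\Sigma_j$ are martingale
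differences whose second moments sum to at most $M$. So
\[
  \bbE\Bigl\|\sum_je_je_j^T-\frac Jd\,I\Bigr\|\le\sqrt M+\eta M .
\]
Insert these bounds and \eqref{eq:J} into \eqref{eq:stein}, and divide by $M$. This gives
\[
  \frac1d\,\bigl|\bbE\nabla\psi(X/\rho)\bigr|\le
  4\eta+\Bigl(1+\frac2{c_\eta\eta}\Bigr)\frac1{\sqrt M}+\frac M{W(\eta\rho)} .
\]
Now let $\rho\to0$, then $M\to\infty$, and finally $\eta\to0$.
\end{proof}

\subsection{Entropy estimates}

\begin{proposition}\label{prop:full}
For all $q\in[0,1]$ we have $\tau(q)=d(q-1)$.
\end{proposition}

\begin{proof}
Let $X$ have law $\mu$, and let $U$ be independent of $X$ with a smooth density $\phi$ supported in $B$. Let
$u_n$ be the density of $2^nX+U$. If $\chi$ is measurable and $|\chi|\le1$, then
$\psi(x)=\int\chi(z)\phi(z-x)\,dz$ belongs to a fixed multiple of $\mathcal C$, and
$\int\chi\nabla u_n=-\bbE\nabla\psi(2^nX)$. By Proposition~\ref{prop:ibp}, $\|\nabla u_n\|_{L^1}\to0$.

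Let $V_n=\lfloor2^nX+U\rfloor\in\bbZ^d$, with integer parts taken coordinatewise. It follows that the
$\ell^1$ distance between the law of $V_n$ and any fixed translate of it tends to $0$. Fix $m\ge1$. Then the
mean $\ell^1$ distance between the conditional law of $V_n$ given $\lfloor2^{-m}V_n\rfloor$, and the uniform
law on the $2^{md}$ possible values, also tends to $0$. By continuity of Shannon entropy,
\[
  H(V_n)-H(\lfloor2^{-m}V_n\rfloor)\longrightarrow md .
\]
Put $H_n=-\sum_{Q\in\cD_n}\mu(Q)\log\mu(Q)$. The vector $V_n$ and the cube of $\cD_n$ containing $X$
determine each other up to a bounded number of choices. The same is true of $\lfloor2^{-m}V_n\rfloor$ and
the cube of $\cD_{n-m}$ containing $X$. Thus $H_n-H_{n-m}\ge md-C$ for all large $n$, where $C$ depends only
on $d$. Since $m$ is arbitrary, $\liminf_n H_n/n\ge d$.

Finally, Jensen's inequality gives $\log Z_n(q)\ge(1-q)H_n$, and H\"older's inequality gives
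$Z_n(q)\le(C2^{nd})^{1-q}$.
\end{proof}

\section{Completing the proofs}\label{sec:complete}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:proj} and \ref{thm:diffuse}]
Theorem~\ref{thm:main} follows from Propositions~\ref{prop:upper} and~\ref{prop:lower}, and
Theorem~\ref{thm:proj} from Propositions~\ref{prop:upperproj} and~\ref{prop:lowerproj}. Under the
hypotheses of Theorem~\ref{thm:diffuse}, Proposition~\ref{prop:full} gives
$D=\min_{q\in[0,1]}(qs+(1-q)d)=\min\{d,s\}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Here $\mu$ is the self-similar measure with weights $p_i=m_i\rho_i^s$. Define $T(q)$ by
$\sum_ip_i^q\rho_i^{-T(q)}=1$, so that $P(q)=qs-T(q)$. Barral and Feng \cite[Theorem~1.1]{BF21} show that
for a dimensional regular IFS there is $\tilde q\in[0,1]$ with the following property: $\tau=T$ on
$[\tilde q,1]$ and, if $\tilde q>0$, then $\tau$ is affine on $[0,\tilde q]$ with $\tau(0)=-d$. It follows
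that $D\ge\min\{d,\min_{[0,1]}P\}$.

Conversely, $D\le-\tau(0)\le d$. Also, subadditivity of $t\mapsto t^q$ and \eqref{eq:MZ} give
$Z_n(q)\le C\sum_wp_w^q\le C'2^{-nT(q)}$, where $w$ runs over the words in $\{1,\dots,\ell\}$ stopped at ratio
$2^{-n}$. So $\tau\ge T$ on $[0,1]$, and $D\le\min_{[0,1]}P$. If all $m_i\le1$, then $P$ is non-increasing and
its minimum is $P(1)=s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perc}]
After a change of coordinates, the disc circumscribed about the square is $B$. By Theorem~\ref{thm:proj}, it
suffices to compute the deterministic number $D(A)$ for each $A$. The projected maps are
$x\mapsto(x+\beta i+\gamma j)/K$, for the pairs $(i,j)$ with $p_{ij}>0$.

In case (i), these maps are distinct and have no exact overlaps. Their ratio is algebraic, so they form a
dimensional regular IFS by \cite{Rap22}. Corollary~\ref{cor:finite}, with expected multiplicities
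$p_{ij}\le1$, gives $D(A)=\min\{1,s\}$.

In case (ii), $A\mu$ is the sum over $z\in\bbZ$ of the images of $A\mu$ under $x\mapsto(x+z)K^{-n}$, with
weights $K^{-ns}c_n(z)$. As in the proof of \eqref{eq:MZ}, the sum $\sum_zc_n(z)^q$ is comparable to
$K^{nqs}\sum_{Q\in\cD_{n'}}(A\mu)(Q)^q$, where $n'=\lceil n\log K\rceil$. So the limit in (ii) equals
$qs-\tau_{A\mu}(q)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hochman}]
By compactness, the ratios lie in some interval $[a,b]\subset(0,1)$. After rescaling, all the maps send $B$
into itself. An uncountable compact metric space carries a fully supported probability measure $\nu$ that is
not purely atomic. Choose an integer $N$ with $Na^d>1$, and let $\Phi$ consist of $N$ independent maps with
law $\nu$. Then $s>d$, and $\theta$ is equivalent to $\nu$. By Theorem~\ref{thm:diffuse}, $\dimh\Lambda=d$
almost surely. The set $\Lambda$ is contained in the attractor of the family.
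\end{proof}

\end{document}
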